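\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Nuc}{\mathrm{Nuc}}
\newcommand{\eNuc}{\mathrm{Nuc}^{\mathrm{Ef}}}
\newcommand{\csNuc}{\mathrm{Nuc}^{\mathrm{CS}}}
\newcommand{\Solid}{\mathrm{Solid}}
\newcommand{\bigS}{\mathcal{S}}
\newcommand{\Dtors}{D_{\mathrm{tors}}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
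\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}

\title{Smashing Ideals of Nuclear and Solid Modules on Formal Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(\X\) be a Noetherian formal scheme whose reduction is quasi-excellent and finite-dimensional.
We classify all smashing ideals, equivalently all idempotent algebras, of Efimov's category \(\eNuc(\X)\) and of the Clausen--Scholze category \(\csNuc(\X)\).
In both cases they correspond to the open coarse ideals of the space of continuous valuations of \(\X\), for a pseudometric defined by orders of contact.
If the reduction is of finite type over \(\mathbb{Z}\), then arbitrary coarse ideals classify the smashing ideals of solid modules on \(\X\).
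It follows that these frames are spatial, and that the telescope conjecture holds for nuclear modules exactly when \(\X\) is a scheme.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines all smashing ideals of the categories of nuclear modules and of solid modules on a formal scheme.

Let \(\X\) be a Noetherian formal scheme such that \(\X_{\mathrm{red}}\) is quasi-excellent and of finite Krull dimension.
We write \(\eNuc(\X)\) and \(\csNuc(\X)\) for the categories of nuclear modules of Efimov \cite{Ef} and of Clausen--Scholze \cite{Sch}.
Matsukawa \cite{Mat} recovered \(\X\) from \(\eNuc(\X)\) by singling out one smashing ideal, the torsion category \(\Dtors(\X)\), and taking its Balmer spectrum.
That spectrum sees only compact objects.
The spectrum of the whole category is given by the frame \(\Sm(\eNuc(\X))\) of all smashing ideals.
Such frames serve as the lattices of open subsets in analytic geometry \cite[Lecture V]{CS}.

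We describe this frame by valuations.
Let \(W(\X)\) be the space of continuous semivaluations of \(\X\) with values in \([0,\infty]\); valuations that differ by a scalar are not identified.
A point \(v\) has a valuation ring \(\sO_v\) and a center \(\p_v\in\X\).
Put \(n(v)=\max(1,1/v(\p_v))\).
If \(v,w\) have the same center \(\p\in\Spf R\subset\X\), their \emph{order of contact} is
\[
c(v,w)=\inf\{m\ge0\mid \p^mB=\p^{m+1}B\}\in\{1,2,\dots,\infty\},\qquad B=\sO_v\otimes_R\sO_w .
\]
For two regular curve germs through a point of a surface, this is the intersection multiplicity.
We set
\begin{equation}\label{eq:rho}
\rho(v,w)=\log\frac{\max(n(v),n(w))}{\min(n(v),n(w),c(v,w))},
\end{equation}
and \(\rho(v,w)=\infty\) if the centers differ.
This is a pseudometric, which does not induce the topology of \(W(\X)\).
For \(F\subset W(\X)\) and \(0\le r<\infty\), put \(N_r(F)=\{w\mid\rho(v,w)\le r\text{ for some }v\in F\}\).

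\begin{defn}
A \emph{coarse ideal} is a nonempty family \(\F\) of closed subsets of \(W(\X)\) which is stable under finite unions and contains every closed subset of \(N_r(F)\), for all \(F\in\F\) and all \(r\).
It is \emph{open} if each member lies in the interior of a member.
\end{defn}

\begin{thm}[Theorem \ref{thm:main}(1)]\label{thm:A}
There are isomorphisms of ordered sets
\[
\Sm(\csNuc(\X))\cong\Sm(\eNuc(\X))\cong\{\text{open coarse ideals of }W(\X)\}.
\]
\end{thm}

For a scheme, the open coarse ideals correspond to the specialization-closed subsets, and Theorem \ref{thm:A} is the classification of Hopkins and Neeman \cite{Ho,Ne}.
Dropping openness gives the answer for the derived category \(\Solid(\X)\) of light solid modules.

\begin{thm}[Theorem \ref{thm:main}(2)]\label{thm:B}
If \(\X_{\mathrm{red}}\) is of finite type over \(\mathbb{Z}\), then
\[
\Sm(\Solid(\X))\cong\{\text{coarse ideals of }W(\X)\}.
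\]
An idempotent algebra is nuclear if and only if its coarse ideal is open.
\end{thm}

Theorem \ref{thm:B} applies in particular to every scheme of finite type over \(\mathbb{Z}\).
By passing to generic fibers, the two theorems also cover nuclear modules on quasi-compact quasi-separated rigid varieties over discretely valued fields, and solid modules on such varieties over local fields (Corollary \ref{cor:generic}).
Non-Noetherian bases such as \(\sO_{\mathbb{C}_p}\) are not treated here.

We deduce that all these frames are spatial (Corollary \ref{cor:spatial}), which fails for general frames of smashing ideals \cite{Ao2,BH}.
If \(\X\) is not a scheme, the telescope conjecture fails for nuclear modules, and there are at least \(2^{2^{\aleph_0}}\) smashing ideals (Corollary \ref{cor:telescope}).
We also characterize \(\Dtors(\X)\) by the order structure alone.
For our formal schemes, this extends Matsukawa's reconstruction from \(\csNuc(\X)\) beyond the affine case with no hypothesis on restriction functors (Corollary \ref{cor:reconstruction}).

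The earlier work known to us constructs particular families of smashing ideals in analytic geometry.
These include the ones coming from Berkovich and adic spectra \cite{CS,RC} and the tempered disk of Bambozzi--Chiarellotto--Vanni \cite{BCV}.
Growth rates of exponents are known to distinguish tensor ideals of right bounded derived categories \cite{MT,Zh}.
Our notion of coarse ideal is modeled on the one used by Chen--Wang for uniform Roe algebras \cite{CW}.

Here is an outline of the proof.
A smashing ideal is determined by the maps from compact objects to the unit that it kills, in the spirit of Krause \cite{Kr}.
Dually, these maps are homology classes of complete complexes.
We measure the size of such a class at each valuation, and so obtain a closed support in \(W(\X)\).
Injectivity comes from a tensor nilpotence theorem whose exponent depends only on the ring.
For surjectivity, we use valuation rings to build classes with prescribed support up to bounded distance.
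The uniformity of the exponent then shows that these classes generate an idempotent with the prescribed coarse ideal.

Section 2 fixes the categories and translates idempotents into homology classes.
Section 3 defines supports and compares them with \(\rho\).
Section 4 contains the nilpotence theorem, and Section 5 constructs the idempotents.
The classification and its consequences are in Section 6.
The appendix proves a uniform bound for perfect complexes.

\subsection*{Assumptions and Notation}

Formal schemes are Noetherian, with quasi-excellent reduction of finite Krull dimension.

In affine statements, \(\X=\Spf R\), where \(R\) is complete for \(I=(g_1,\dots,g_l)\) and \(l\ge1\).
Then \(R\) is finite-dimensional, and it is quasi-excellent by a theorem of Gabber \cite{KS}.
We write \(K_L\) for the Koszul complex on \(g_1^L,\dots,g_l^L\) and \(\kappa_L:R\to K_L\) for its unit.

Tensor products of complexes are derived, and \(P^*\) denotes the dual of a perfect complex \(P\).

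\section{Preliminaries}

\subsection{Smashing ideals}

Let \(T\) be a presentably symmetric monoidal stable \(\infty\)-category.
Its smashing ideals correspond to the cofiber sequences \(e\to1\to f\) with \(e\otimes f=0\).
The ideal is \(e\otimes T\), and \(f\) is an idempotent commutative algebra.
We denote the ideal simply by \(e\).
These ideals form a frame \(\Sm(T)\), in which \(e\le e'\) if and only if \(e\otimes f'=0\).
Directed suprema are computed by filtered colimits.
A fully faithful symmetric monoidal left adjoint induces an order embedding on \(\Sm\), and \(\Sm\) carries limits of such categories to limits of ordered sets.
See \cite{BF}, \cite[Lecture V]{CS} and \cite{Ao}.

A map in a compactly generated category is \emph{phantom} if its composite with every map from a compact object is null.

\begin{lem}\label{lem:phantom}
If \(X\) is a sequential colimit of compact objects \(X_j\), then any composite of two phantom maps \(X\to Y\to Z\) is null.
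\end{lem}
\begin{proof}
The first map factors through the cofiber \(\bigoplus_jX_j[1]\) of \(\bigoplus_jX_j\to X\).
The second map kills every map from this sum.
\end{proof}

\subsection{Nuclear and solid modules}

Let \(\widehat D(R)\) be the category of derived \(I\)-complete complexes, with the completed tensor product.
It is compactly generated by the perfect complexes supported on \(V(I)\).
Let \(\cC\subset\widehat D(R)\) consist of the \(\omega_1\)-compact objects, that is, the sequential colimits of compact objects.
Let \(\cC_b\subset\cC\) be the thick subcategory generated by the completion of \(R^{\oplus\mathbb{N}}\).
Both contain all perfect complexes and are stable under tensor products.
Put
\[
\Solid(R)=\Ind(\cC_b^\op)\ \subset\ \bigS(R)=\Ind(\cC^\op),
\]
and write \(Q^\vee\) for the compact object attached to \(Q\in\cC\).
The category \(\Solid(R)\) is generated by \(\prod_{\mathbb{N}}R\).
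If \(R/I\) is of finite type over \(\mathbb{Z}\), it is the derived category of light solid modules over the Huber pair \((R,R)\); see \cite[Section 7]{Ef} and \cite{RC}.

An object \(X\) of either category is \emph{nuclear} if \(\RHom(A,1)\otimes X\to\RHom(A,X)\) is invertible for all compact \(A\).
Nuclear objects are stable under colimits and tensor products.
We use the following results of Efimov \cite[Proposition 1.34, Theorem 4.2, Propositions 7.4 and 7.5, Corollary 7.6]{Ef}.
\begin{itemize}
\item[(N1)] There are natural symmetric monoidal equivalences
\[
\csNuc(\Spf R)\cong\Nuc(\Solid(R)),\qquad \eNuc(\Spf R)\cong\Nuc(\bigS(R)).
\]
The inclusion \(\Solid(R)\subset\bigS(R)\) embeds the first category in the second.
\item[(N2)] For \(P\in\cC_b\), the object \(\RHom(P^\vee,1)\) of \(\Solid(R)\) is nuclear.
\end{itemize}
For general \(\X\), we define \(\csNuc(\X)\), \(\eNuc(\X)\) and \(\Solid(\X)\) as limits over the affine open subsets.
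For the nuclear categories this agrees with \cite{Mat}, by the descent theorem proved there.

A map \(\tau:Q'\to Q\) in \(\cC\), respectively \(\cC_b\), is \emph{trace class} if it is a composite
\[
Q'\xrightarrow{\eta\otimes1}Q\otimes P\otimes Q'\xrightarrow{1\otimes\epsilon}Q
\]
with \(P\) in the same category, \(\eta:R\to Q\otimes P\) and \(\epsilon:P\otimes Q'\to R\).

\begin{lem}\label{lem:trace}
\begin{enumerate}
\item If \(X\in\bigS(R)\) is nuclear, then each map \(Q^\vee\to X\) factors through \(\tau^\vee:Q^\vee\to Q'^\vee\) for some trace class map \(\tau\) in \(\cC\).
\item If \(\tau\) is trace class in \(\cC_b\), then \(\tau^\vee\) factors through a nuclear object of \(\Solid(R)\).
\end{enumerate}
\end{lem}
\begin{proof}
(1) The map corresponds to a map \(1\to\RHom(Q^\vee,1)\otimes X\).
As \(1\) is compact, this factors through \(P^\vee\otimes Q'^\vee\) for some \(P^\vee\to\RHom(Q^\vee,1)\) and \(Q'^\vee\to X\).
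The resulting maps \(Q^\vee\otimes P^\vee\to1\) and \(1\to P^\vee\otimes Q'^\vee\) are the required \(\eta^\vee\) and \(\epsilon^\vee\).

(2) The maps \(\eta^\vee\) and \(\epsilon^\vee\) factor \(\tau^\vee\) as \(Q^\vee\to\RHom(P^\vee,1)\to Q'^\vee\).
Apply (N2).
\end{proof}

\subsection{Elements}

An \emph{element} is a map \(x:R\to Q\) in \(D(R)\), that is, a complex with a class in \(H_0(Q)\).
We call \(x\) perfect if \(Q\) is perfect, and we say that \(x\) is in \(\cC\) or \(\cC_b\) if \(Q\) is.
We write \(y\preceq x\) if \(y\) factors through \(x\).
If \(\gamma_x:M\to R\) denotes the fiber of \(x\), this means \(y\gamma_x=0\).

Two elements have a direct sum \((x,y)\), a tensor product \(x\otimes y\), and a \emph{join}
\[
x*y:R\to\cone(\gamma_x\otimes\gamma_y).
\]
In \(\cC\), the tensor products are completed.
Note that \(\cone((x*y)^\vee)=\cone(x^\vee)\otimes\cone(y^\vee)\) as objects under \(1\).

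\begin{defn}
For \(e\in\Sm(\bigS(R))\), let \(E(e)\) be the class of elements \(x\) in \(\cC\) such that \(x^\vee:Q^\vee\to1\) factors through \(e\).
\end{defn}

If \(e\to1\) is a filtered colimit of maps \(x_\alpha^\vee\), then \(x\in E(e)\) if and only if \(x\preceq x_\alpha\) for some \(\alpha\).

\begin{lem}\label{lem:E}
Let \(e,e'\in\Sm(\bigS(R))\).
\begin{enumerate}
\item \(E(e)\) is stable under finite direct sums and joins.
\item For \(x\in E(e)\) and \(k\ge1\), there is \(y\in E(e)\) with \(x\preceq y^{\otimes k}\).
\item \(e\le e'\) if and only if \(E(e)\subset E(e')\).
\end{enumerate}
\end{lem}
\begin{proof}
(1) Direct sums are clear.
An element \(x\) lies in \(E(e)\) exactly when \(1\to f\) factors through \(\cone(x^\vee)\).
So the claim for joins follows from \(f\otimes f\cong f\).

(2) We have \(e\cong e^{\otimes k}\) over \(1\), and \(e^{\otimes k}\to1\) is the colimit of the maps \((x_\alpha^{\otimes k})^\vee\).

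(3) Suppose that \(E(e)\subset E(e')\).
Then \(e\to1\to f'\) is null on each term of a presentation of \(e\) as a filtered colimit of compact objects.
Its tensor product with \(e\otimes f'\) is therefore phantom.
It is also invertible, so \(e\otimes f'=0\).
The converse is clear.
\end{proof}

\section{Supports in the space of valuations}

We now attach a closed support to each element.
Proposition \ref{prop:spread} shows that supports cannot separate points at bounded distance.
Proposition \ref{prop:separate} shows that this is the only restriction.

\subsection{The space of valuations}

Let \(W=W(\Spf R)\) be the set of maps \(v:R\to[0,\infty]\) such that
\[
v(0)=\infty,\quad v(1)=0,\quad v(ab)=v(a)+v(b),\quad v(a+b)\ge\min(v(a),v(b)),\quad v(I)>0.
\]
Here \(v(J)\) is the minimum of \(v\) on an ideal \(J\).
We give \(W\) the topology of pointwise convergence.
The sets \(W_a=\{v\mid v(I)\ge1/a\}\) are compact, and their interiors cover \(W\).
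If \(R/I\) is countable, then \(W\) is second countable, because its topology is induced by a countable dense subset of \(R\).

The center of \(v\) is \(\p_v=\{a\mid v(a)>0\}\), and \(\sO_v\) is the valuation ring of \(v\) in the residue field of \(v^{-1}(\infty)\).
We call \(v\) trivial if \(v(\p_v)=\infty\).
Choose an extension of valued rings \(\sO_v\subset V_v\), where \(V_v\) is a valuation ring with value group \(\mathbb{R}\).
Let \(\m_v\) be its maximal ideal, and let \(t^a\in V_v\) denote an element of valuation \(a\), with \(t^\infty=0\).
By faithful flatness, \(c(v,w)\) can be computed with \(V_v\otimes_RV_w\).
Recall that a finitely presented \(V_v\)-module is a finite direct sum of modules \(V_v/t^a\), and that a perfect complex over \(V_v\) is a finite direct sum of their shifts.

For affine open subsets \(U'\subset U\), restriction identifies \(W(U')\) with the closed subset of \(W(U)\) of valuations centered in \(U'\).
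It preserves \(n(v)\) and \(c(v,w)\), which depend only on infinitesimal neighborhoods of the center.
Gluing gives the locally compact, \(\sigma\)-compact Hausdorff space \(W(\X)\), together with the function \(\rho\) of \eqref{eq:rho}.

\begin{lem}\label{lem:pure}
Let \(v,w\) have center \(\p\), and let \(1\le m<c(v,w)\) be an integer.
If \(H\) is a \(V_v\)-module killed by \(\p^m\m_v\), then \(H\to H\otimes_RV_w\) is injective.
\end{lem}
\begin{proof}
Put \(B=V_v\otimes_RV_w\).
Since \(c(v,w)>1\), we have \(v(\p)<\infty\).
Suppose that \(t^a\in t^bB\), where \(t^a,t^b\in V_v\), \(a\le mv(\p)\) and \(a<b\).
Iterating shows that \(t^a\in t^{b'}B\) for all finite \(b'\).
This gives \(\p^mB=\p^{m+1}B\), a contradiction.
Hence \(V_v/\mathfrak{a}\to B/\mathfrak{a}B\) is injective for every ideal \(\mathfrak{a}\supset\p^m\m_v\).
The module \(H\) is a filtered colimit of finite direct sums of such cyclic modules.
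\end{proof}

\begin{lem}\label{lem:metric}
The function \(\rho\) is a pseudometric with values in \([0,\infty]\), and \(\rho(v,\lambda v)\le|\log\lambda|\) for \(\lambda>0\).
\end{lem}
\begin{proof}
If \(v\) is nontrivial, multiplication \(\sO_v\otimes_R\sO_v\to\sO_v\) shows that \(c(v,\lambda v)=\infty\).
If \(v\) is trivial, then \(\lambda v=v\) and \(n(v)=1\).
This gives the inequality.

Next let \(u,v,w\) have center \(\p\), and let \(1\le m<\min(c(u,v),c(v,w))\).
Two applications of Lemma \ref{lem:pure} embed \(V_v/\p^m\m_v\) in \(V_u\otimes_R(V_v/\p^m\m_v)\otimes_RV_w\).
In this algebra \(\p^m\ne0=\p^{m+1}\), so \(c(u,w)>m\).
Thus \(c(u,w)\ge\min(c(u,v),c(v,w))\).
After possibly exchanging \(u\) and \(w\), the denominator of \eqref{eq:rho} for \((u,w)\) is at least the denominator \(k\) for \((u,v)\).
Both \(n(u)/k\) and \(n(w)/k=(n(w)/n(v))(n(v)/k)\) are at most \(\exp(\rho(u,v)+\rho(v,w))\).
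\end{proof}

\subsection{The size of an element}

\begin{defn}
For an element \(x:R\to Q\), a point \(v\in W\) and \(0<\lambda<\infty\), put
\[
s_x(v,\lambda)=\inf\{\mu\ge0\mid t^\mu x=0\text{ in }H_0(Q\otimes_RV_v/t^\lambda)\},\qquad d_x(v,\lambda)=\lambda-s_x(v,\lambda).
\]
We omit \(\lambda\) when \(\lambda=1\), so that \(s_x(v,\lambda)=\lambda s_x(v/\lambda)\).
The \emph{support} of \(x\) is
\[
\supp x=\{v\in W\mid s_x(v)\ge1/2\}.
\]
\end{defn}

Completing \(Q\) does not change \(s_x\).
We have \(s_{(x,y)}=\max(s_x,s_y)\), and \(s_y\le s_x\) if \(y\preceq x\).
For a filtered colimit \(x=\colim x_\alpha\), the function \(s_x\) is the decreasing limit of the \(s_{x_\alpha}\).
Every element is a filtered colimit of perfect elements, which we call its \emph{approximants}.

Let \(x\) be perfect, and represent it by a cycle in a bounded complex \(Q\) of finite projective modules.
Its class in \(M=\operatorname{coker}(Q_1\to Q_0)\) has the same function \(s\), because \(H_0(Q\otimes A)\subset M\otimes A\) for every \(R\)-algebra \(A\).
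Conversely, replacing a module by a two-term free presentation does not change \(s\).
We pass freely between perfect elements and elements of finitely presented modules.

Over \(V_v\), a perfect element is a direct sum of a zero element and finitely many elements \(t^b\in V_v/t^a\) with \(0\le b<a\le\infty\).
We call these pairs \((b,a)\) its \emph{bars} at \(v\).
Then
\begin{equation}\label{eq:bars}
s_x(v,\lambda)=\max\Bigl(0,\ \max_{(b,a)}\bigl(\min(a,\lambda)-b\bigr)\Bigr).
\end{equation}
It follows that \(s_x(v,\lambda)\) and \(d_x(v,\lambda)\) are nondecreasing in \(\lambda\), for every element \(x\).
The bars of \(x\otimes y\) are the pairs \((b+b',\min(a,a'))\) with \(b+b'<\min(a,a')\), where \((b,a)\) and \((b',a')\) are bars of \(x\) and \(y\).

For example, for \(J=(h_1,\dots,h_q)\), the element \(h^{(m)}=(h_1^m,\dots,h_q^m)\) of \(R^q\) satisfies \(d_{h^{(m)}}(v)=\min(1,mv(J))\).

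\begin{lem}\label{lem:size}
Let \(x,y\) be elements and let \(0<\delta\le1\).
\begin{enumerate}
\item The function \(s_x\) is upper semicontinuous on \(W\), and it is continuous if \(x\) is perfect.
In particular, \(\supp x\) is closed.
\item \(s_{x\otimes y}\le\min(s_x,s_y)\), \(d_{x\otimes y}\le d_x+d_y\), and \(s_{x*y}\le s_x+s_y\).
\item If \(s_{x\otimes x}(v)\ge\delta\), then \(v/\lambda\in\supp x\) for some \(\lambda\in[\delta,1]\).
\item If \(k>2/\delta\) and \(s_{x^{\otimes k}}(v)\ge\delta\), then \(d_{x^{*k}}(v)\le\delta\).
\end{enumerate}
\end{lem}
\begin{proof}
All statements pass from the approximants to the colimit; for (3), use the compactness of \([\delta,1]\).
So let \(x,y\) be perfect.

(1) For a finitely presented module \(M\), the length of \(M\otimes V_v/t^1\) is \(\min_j(v(\mathrm{Fitt}_jM)+j)\), where \(V_v/t^a\) has length \(a\).
This is continuous in \(v\).
For \(x\in M\), the number \(s_x(v)\) is the difference of these lengths for \(M\) and \(M/Rx\).

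(2) The first two inequalities follow from \eqref{eq:bars}.
For the third, let \(x^\perp:R\to M^*\) be the dual of \(\gamma_x:M\to R\).
The image of \(H_0(M\otimes V_v/t^\lambda)\to V_v/t^\lambda\) is the annihilator of \(x\), which is generated by \(t^{s_x(v,\lambda)}\).
Dualizing the bars \((b,a)\) of \(x^\perp\) shows that this image is also generated by the elements \(t^{b+\max(0,\lambda-a)}\).
Comparing with \eqref{eq:bars} gives
\begin{equation}\label{eq:dual}
s_x(v,\lambda)+s_{x^\perp}(v,\lambda)=\lambda.
\end{equation}
Since \((x*y)^\perp=x^\perp\otimes y^\perp\), the third inequality follows from the second.

(3) There is a bar \((b,a)\) of \(x\) with \(\lambda=\min(a,1)\ge2b+\delta\).
Then \(s_x(v,\lambda)\ge\lambda-b\ge\lambda/2\).

(4) The hypothesis gives a bar \((b,a)\) of \(x\) with \(b\le1/k\) and \(a\ge\delta\).
Hence \(s_x(v,\delta)>\delta/2\).
If \(d_{x^{*k}}(v)=s_{(x^\perp)^{\otimes k}}(v)\) were at least \(\delta\), the same argument would give \(s_{x^\perp}(v,\delta)>\delta/2\).
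This contradicts \eqref{eq:dual}.
\end{proof}

\subsection{Supports and contact}

\begin{prop}\label{prop:spread}
Let \(C\ge1\) and \(\varepsilon=1/(9C^2)\).
If \(\rho(v,w)\le\log C\) and \(d_x(v)\le\varepsilon\), then \(s_x(w)\ge\varepsilon\).
\end{prop}
\begin{proof}
Passing to approximants, we may assume that \(x\) lies in a finitely presented module \(M\).
Let \(\p\) be the common center, and put \(n=n(v)\) and \(n'=n(w)\).

Suppose first that \(n<8C\).
Then \(v(\p)\) and \(w(\p)\) are at least \(\lambda=1/(8C^2)\).
So \(V_v/t^\lambda\) and \(V_w/t^\lambda\) are algebras over the residue field \(k(\p)\).
Since \(d_x(v,\lambda)\le\varepsilon<\lambda\), the class of \(x\) in \(M\otimes k(\p)\) is nonzero.
Hence \(s_x(w)\ge s_x(w,\lambda)=\lambda\).

Suppose next that \(n\ge8C\), so that \(v(\p)=1/n\) and \(w(\p)=1/n'\).
Put \(m=\lceil n/C\rceil-1\) and \(q=\lceil m/4\rceil\).
Then
\[
\max(7,n/(2C))\le m<\min(n,n',c(v,w)),\qquad q<m/2.
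\]
We have \(s_x(v,m/n)\ge m/n-\varepsilon\ge m/(2n)>q/n\).
Thus \(\p^qx\ne0\) in \(M\otimes V_v/\p^m\).
By Lemma \ref{lem:pure}, this persists in \(M\otimes V_v\otimes V_w/\p^m\).
So \(\p^qx\ne0\) in \(M\otimes V_w/\p^m\), and
\[
s_x(w)\ge s_x(w,m/n')\ge q/n'\ge n/(8Cn')\ge1/(8C^2).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:separate}
Let \(F\subset W\) be closed and let \(0<\delta<1\).
There is an element \(u\) of an \(R\)-module such that \(d_u\le\delta\) on \(F\) and \(\supp u\subset N_r(F)\), where \(r=\log(16/\delta)\).
\end{prop}
\begin{proof}
Put \(\theta=\delta/4\).

\emph{Step 1: one valuation.}
Let \(v\in W\) have center \(\p\), and put \(n=n(v)\) and \(m=\lfloor\theta n\rfloor\).
Let \(u_v\) be a generator of \(\p^mV_v\), viewed as an element of the \(R\)-module \(V_v/t^1\).
Its valuation is at most \(\theta\).
The multiplication map \(V_v/t^1\otimes_RV_v/t^1\to V_v/t^1\) therefore gives \(d_{u_v}(v)\le\theta\).

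We claim that \(\supp u_v\subset N_r(\{v\})\).
Let \(w\in\supp u_v\), and put \(B=V_v/t^1\otimes_RV_w/t^1\).
Then \(\p^mB=u_vB\ne0\).
Each factor of \(B\) has a single prime ideal, lying over the center, so \(w\) has center \(\p\).
As \(\p^{\lceil n\rceil}B=0\) and \(\p^mB\ne0\), we get \(c(v,w)\ge m+1\).

Now let \(t^\mu\) denote elements of \(V_w\).
By assumption, \(t^\mu\p^mB\ne0\) for all \(\mu<1/2\).
This forces \(\lceil n\rceil w(\p)\ge1/2\), and so \(n(w)\le4n\).
If \(m\ge1\), it also forces \(mw(\p)\le1/2\).
Thus \(n(w)\ge m+1\) in every case.
Since \(m+1>\theta n\), we obtain \(\rho(v,w)\le\log(4/\theta)=r\).

\emph{Step 2: separating \(F\) from one point.}
Let \(w\notin N_r(F)\).
We find an element \(z\) of a finitely presented module with \(d_z<2\theta\) on \(F\) and \(s_z(w)<1/2\).
By Step 1, for each \(v\in F\), some approximant \(z_v\) of \(u_v\) satisfies \(s_{z_v}(w)<1/2\).
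By continuity, \(d_{z_v}<2\theta\) near \(v\).
Choose \(k\ge1\) with \(kw(I)\ge1\).
Then \(s_{g^{(k)}}(w)=0\), and \(d_{g^{(k)}}<2\theta\) outside a compact subset of \(W\).
So we can take for \(z\) the direct sum of \(g^{(k)}\) and finitely many \(z_v\).

\emph{Step 3: the element \(u\).}
Put
\[
u=(t^{2\theta})_{v\in F}\in\prod_{v\in F}V_v/t^{1-2\theta}.
\]
Projection and multiplication give \(d_u\le4\theta=\delta\) on \(F\).
Let \(w\) and \(z\in M\) be as in Step 2.
At each \(v\in F\), the element \(z\) has a bar \((b,a)\) with \(b\le2\theta\) and \(a\ge1-2\theta\).
This yields an \(R\)-linear map \(M\to V_v/t^{1-2\theta}\) sending \(z\) to \(t^{2\theta}\).
Hence \(u\preceq z\), and \(w\notin\supp u\).
\end{proof}

\section{Nilpotence and the coarse ideal of an idempotent}

The goal of this section is Proposition \ref{prop:injective}, which says that supports distinguish smashing ideals.
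It rests on the following theorem, which uses the appendix.

\begin{thm}\label{thm:nilpotence}
There is an integer \(N\ge2\), depending only on \(R\), with the following property.
If \(x,x'\) are elements in \(\cC\) and \(d_{x'}<1/2\) on \(\supp x\), then \(x^{\otimes N}\preceq(x')^{*N}\).
\end{thm}
\begin{proof}
Let \(N_0\) be the integer of Proposition \ref{prop:uniform}.
Put \(k=2N_0\) and \(N=2k\).
Write \(\phi=x\gamma_{x'}:M\to R\to Q\).
We must show that \(\phi^{\otimes N}=0\).

Fix \(L\ge1\) and a map \(P\to M\) from a perfect complex.
We first show that the composite
\begin{equation}\label{eq:null}
P^{\otimes k}\to M^{\otimes k}\xrightarrow{\phi^{\otimes k}}Q^{\otimes k}\to Q^{\otimes k}\otimes K_L
\end{equation}
is null.
Let \(x_P:R\to\cone(P\to R)\) be the canonical element, and put \(z=x_P^\perp:R\to P^*\).
Since \(x'\preceq x_P\), equation \eqref{eq:dual} gives \(s_z\le d_{x'}\).
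Thus \(\supp z\) and \(\supp x\) are disjoint.
By compactness, some approximant \(x_\alpha\) of \(x\) has support disjoint from \(W_L\cap\supp z\).
Then the support of \(y=z\otimes x_\alpha\) misses \(W_L\).
By Lemma \ref{lem:size}(3), \(s_{y\otimes y}=0\) on \(W_L\).

We claim that \(y\otimes y\otimes\kappa_L\) vanishes over every discrete valuation ring \(V\) with a map \(R\to V\).
If \(IV=V\), then \(K_L\otimes V=0\).
Otherwise \(V\) defines a point \(v\in W\), and \(s_{y\otimes y}(v,\lambda)=0\) for all finite \(\lambda\le Lv(I)\).
So every bar \((b,a)\) of \(y\otimes y\) at \(v\) has \(b\ge Lv(I)\).
Hence \(y\otimes y\) vanishes over \(V_v/I^L\), then over \(\sO_v/I^L\) by faithful flatness, and so over \(V/I^L\).
The unit of \(K_L\otimes V\) factors through \(V/I^L\), because \(IV\) is generated by one of the \(g_i\).
This proves the claim.

Proposition \ref{prop:uniform} and the multiplication of \(K_L\) now give \(y^{\otimes k}\otimes\kappa_L=0\).
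Therefore \eqref{eq:null} is null.

Next, \(\phi^{\otimes k}\) is phantom in \(\widehat D(R)\).
Indeed, let \(A\) be a perfect complex supported on \(V(I)\).
Any map \(A\to M^{\otimes k}\) factors through some \(P^{\otimes k}\).
For large \(L\), the \(g_i^L\) act by zero on \(A^*\), so \(A^*\to A^*\otimes K_L\) is a split monomorphism.
Hence a map \(A\to Q^{\otimes k}\) is null as soon as its composite to \(Q^{\otimes k}\otimes K_L\) is null.

The tensor product of a phantom map in \(\widehat D(R)\) with any object is phantom.
This is clear for perfect complexes, and it follows in general by filtered colimits.
So \(\phi^{\otimes 2k}\) is a composite of two phantom maps.
Its source is \(\omega_1\)-compact, and it is null by Lemma \ref{lem:phantom}.
\end{proof}

\begin{defn}
For \(e\in\Sm(\bigS(R))\), let \(\F(e)\) be the family of closed subsets of \(W\) that are contained in \(\supp x\) for some \(x\in E(e)\).
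\end{defn}

\begin{prop}\label{prop:injective}
Let \(e,e'\in\Sm(\bigS(R))\).
\begin{enumerate}
\item \(\F(e)\) is a coarse ideal.
\item If \(e\) is nuclear, then \(\F(e)\) is open.
\item \(e\le e'\) if and only if \(\F(e)\subset\F(e')\).
\end{enumerate}
\end{prop}
\begin{proof}
Lemma \ref{lem:E}(1), (2) and Lemma \ref{lem:size}(4) give the following statement.
\begin{itemize}
\item[\((\dagger)\)] For \(x\in E(e)\) and \(0<\delta\le1\), there is \(x'\in E(e)\) with \(d_{x'}\le\delta\) on \(\{s_x\ge\delta\}\).
\end{itemize}
In particular, \(\{s_x\ge\delta\}\in\F(e)\) for all \(x\in E(e)\) and \(\delta>0\).

(1) Direct sums show that \(\F(e)\) is stable under finite unions.
Given \(x\in E(e)\) and \(C\ge1\), apply \((\dagger)\) with \(\delta=1/(9C^2)\).
Proposition \ref{prop:spread} gives \(N_{\log C}(\supp x)\subset\{s_{x'}\ge\delta\}\), and the latter set lies in \(\F(e)\).

(2) Let \(x:R\to Q\) lie in \(E(e)\).
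By Lemma \ref{lem:trace}(1), \(x=\tau x'\) with \(x'\in E(e)\) and \(\tau\) trace class, given by \((P,\eta,\epsilon)\).
Let \(v\in\supp x\), and choose \(L\) with \(v\in W_L\).
Completion has no effect on \((Q\otimes K_L)\otimes P\).
Hence \(\eta\otimes\kappa_L\) lifts to a map \(R\to Q_0\otimes P\), for some perfect \(Q_0\to Q\otimes K_L\).
Pairing this lift with \(x'\) through \(\epsilon\) gives a perfect element \(z:R\to Q_0\) with
\[
x\otimes\kappa_L\preceq z\preceq x'.
\]
The differential of \(K_L\otimes V_v/t^1\) is zero, so \(s_z(v)\ge s_{x\otimes\kappa_L}(v)=s_x(v)\ge1/2\).
By continuity, \(s_{x'}\ge s_z>1/4\) near \(v\).
Thus \(\supp x\) lies in the interior of \(\{s_{x'}\ge1/4\}\).

(3) Suppose that \(\F(e)\subset\F(e')\), and let \(x\in E(e)\).
Choose \(y\in E(e)\) with \(x\preceq y^{\otimes N}\).
Since \(\supp y\in\F(e')\), statement \((\dagger)\) gives \(x'\in E(e')\) with \(d_{x'}\le1/4\) on \(\supp y\).
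By Theorem \ref{thm:nilpotence}, \(x\preceq(x')^{*N}\), so \(x\in E(e')\).
Lemma \ref{lem:E}(3) gives \(e\le e'\).
The converse is clear.
\end{proof}

\section{Construction of smashing ideals}

We now realize coarse ideals by idempotents (Proposition \ref{prop:surjective}).
Two lemmas prepare the proof.
The first produces an idempotent from a family of elements.
It uses the reflection theorem of Ragimov--Schlank \cite{RS}: a full subcategory of a presentable \(\infty\)-category that is closed under limits and colimits is reflective.
Barthel--Heard \cite{BH} use that theorem in a similar way for idempotent ideals of rings.

\begin{lem}\label{lem:generate}
Let \(\cG\) be a nonempty set of elements in \(\cC_b\) with the following property:
\begin{equation}\label{eq:root}
\text{for each }z\in\cG\text{ there are }y\in\cG\text{ and }k\ge1\text{ with }z\preceq(y\otimes y)^{*k}.
\end{equation}
Let \(\cL\subset\Solid(R)\) consist of the objects \(X\) such that \(z^\vee\otimes X\) is null for all \(z\in\cG\).
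Then there is \(e\in\Sm(\Solid(R))\) with \(\cL=\{X\mid e\otimes X=0\}\).
Moreover, \(x\in E(e)\) if and only if \(x\preceq z_1*\dots*z_j\) for some \(z_1,\dots,z_j\in\cG\).
\end{lem}
\begin{proof}
The map \(z^\vee\otimes X\) is null exactly when \(X\to\cone(z^\vee)\otimes X\) is a split monomorphism.
This condition on \(z\) is stable under joins and under passing to smaller elements for \(\preceq\).
By \eqref{eq:root}, we therefore have
\begin{equation}\label{eq:squares}
X\in\cL\quad\text{if }y^\vee\otimes y^\vee\otimes X\text{ is null for all }y\in\cG.
\end{equation}

Let \(X'\to X\to X''\) be a cofiber sequence with \(X',X''\in\cL\).
For \(y\in\cG\), the map \(y^\vee\otimes X\) factors through \(X'\).
So \(y^\vee\otimes y^\vee\otimes X\) factors through the null map \(y^\vee\otimes X'\).
Thus \(\cL\) is closed under extensions.
It is clearly closed under shifts, sums and tensoring with any object.
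For \(z:R\to Q\), the map \(z^\vee\otimes X\) is adjoint to \(X\to\RHom(Q^\vee,X)\).
Hence \(\cL\) is also closed under products and under \(\RHom(Y,-)\) for all \(Y\).

By the reflection theorem, there is a cofiber sequence \(e\to1\to f\) with \(f\in\cL\) and \(e\) left orthogonal to \(\cL\).
For any \(X\), the object \(e\otimes X\) is again left orthogonal to \(\cL\), and \(f\otimes X\in\cL\).
It follows that \(\cL=\{X\mid e\otimes X=0\}\).
In particular, \(e\otimes f=0\).

We have \(\cG\subset E(e)\), so one implication of the last statement follows from Lemma \ref{lem:E}(1).
For the other, note that \(\cG\) is the directed union of its countable subsets satisfying \eqref{eq:root}, and that \(e\) is the colimit of their idempotents.
So we may assume that \(\cG\) is countable.
List its members as \(z_1,z_2,\dots\), repeating each infinitely often, and put
\[
X=\colim_j\ \cone(z_1^\vee)\otimes\dots\otimes\cone(z_j^\vee).
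\]
For \(y\in\cG\) and compact \(A\), the map \(A\otimes y^\vee\otimes X\) is phantom, since \(y^\vee\) becomes null in \(\cone(y^\vee)\).
By Lemma \ref{lem:phantom} and \eqref{eq:squares}, \(X\in\cL\).
Hence \(1\to X\) factors through \(f\).
If \(x\in E(e)\), then \(x^\vee\) becomes null in \(X\), and so in some finite stage.
This says that \(x\preceq z_1*\dots*z_j\).
\end{proof}

\begin{lem}\label{lem:test}
Let \(\F\) be a coarse ideal of \(W\), let \(F\in\F\), and let \(0<\delta<1\).
\begin{enumerate}
\item If \(R/I\) is countable, there is an element \(x\) in \(\cC_b\) with \(d_x\le\delta\) on \(F\) and \(\supp x\in\F\).
\item If \(\F\) is open, such an element exists with no countability assumption.
It can be chosen of the form \(x=\tau\tilde x\), where \(\tau\) is trace class in \(\cC_b\) and \(\supp\tilde x\in\F\).
\end{enumerate}
\end{lem}
\begin{proof}
Put \(\theta=\delta/5\).
Proposition \ref{prop:separate} gives an element \(u\) of a module with \(d_u\le\theta\) on \(F\) and \(\supp u\in\F\).
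Write \(u\) as a directed colimit of elements \(u_\alpha\) of finitely presented modules \(M_\alpha\).
Then \(d_{u_\alpha}\le\theta\) on \(F\), and \(\supp u=\bigcap_\alpha\supp u_\alpha\).

(1) As \(W\) is second countable, some increasing sequence of indices gives the same intersection.
The colimit of the \(M_\alpha\) along this sequence is countably presented.
Take for \(x\) the corresponding element of the completion of a two-term countable free presentation.

(2) Choose \(G\in\F\) whose interior contains \(\supp u\).
For each \(j\ge0\), compactness gives an index \(\alpha\) with \(\supp u_\alpha\cap W_{2^{j+1}}\subset G\).
Let \(u_j\) be the class of \(u_\alpha\) in \(M_\alpha/I^{2^j}M_\alpha\).
On \(W_{2^j}\), we have \(s_{u_j}=s_{u_\alpha}\).
Outside \(W_{2^{j+1}}\), we have \(s_{u_j}(v)\le2^jv(I)<1/2\).
Hence
\[
\supp u_j\subset G,\qquad d_{u_j}\le\theta\text{ on }F\cap W_{2^j}.
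\]
Regard \(u_j\) as a cycle in a two-term finite free presentation \(P_j\), and put \(m_j=\lfloor\theta2^j\rfloor\).
Let \(Q\in\cC_b\) be the completion of \(\bigoplus_{j\ge0}\bigoplus_{i=1}^lP_j\).
Since \(m_j\to\infty\), we can define an element and an endomorphism of \(Q\) by
\[
\tilde x=(g_i^{m_j}u_j)_{i,j},\qquad \tau=\operatorname{diag}(g_i^{m_j})_{i,j}.
\]
The map \(\tau\) is trace class.
To see this, let \(P\) be the completion of \(\bigoplus_{j,i}P_j^*\), let \(\epsilon\) be the sum of the evaluations, and let \(\eta\) be the convergent sum \(\sum_{i,j}g_i^{m_j}\mathrm{coev}_{P_j}\).
Put \(x=\tau\tilde x\).

At each \(v\in W\), only finitely many components of \(\tilde x\) are nonzero modulo \(t^1\).
So \(\supp x\subset\supp\tilde x\subset G\).
Finally, let \(v\in F\), and let \(j\ge0\) be least with \(v\in W_{2^j}\).
We have \(g^{(2m_j)}\otimes u_j\preceq x\).
If \(j=0\), then \(m_j=0\) and \(d_x(v)\le\theta\).
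Otherwise \(v(I)<2^{1-j}\), and \(d_x(v)\le\theta+2m_jv(I)\le5\theta\).
\end{proof}

\begin{prop}\label{prop:surjective}
Let \(\F\) be a coarse ideal of \(W\).
Assume that \(R/I\) is countable or that \(\F\) is open.
Then \(\F=\F(e)\) for some \(e\in\Sm(\Solid(R))\).
If \(\F\) is open, then \(e\) is nuclear in \(\Solid(R)\).
\end{prop}
\begin{proof}
Let \(N\) be as in Theorem \ref{thm:nilpotence}, and put
\[
\cG=\{x^{\otimes N}\mid x\text{ is an element in }\cC_b\text{ with }\supp x\in\F\},
\]
taken up to isomorphism.
Let \(x^{\otimes N}\in\cG\).
Lemma \ref{lem:test} gives \(x'\) with \(\supp x'\in\F\) and \(d_{x'}\le1/(5N)\) on \(\supp x\).
Put \(y=(x')^{\otimes N}\in\cG\).
Then \(d_{y\otimes y}<1/2\) on \(\supp x\), and Theorem \ref{thm:nilpotence} gives
\begin{equation}\label{eq:dominate}
x^{\otimes N}\preceq(y\otimes y)^{*N}.
\end{equation}
So \eqref{eq:root} holds.
Let \(e\to1\to f\) and \(\cL\) be given by Lemma \ref{lem:generate}.

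The same choice of \(x'\), made for an arbitrary \(F\in\F\), gives \(F\subset\supp y\).
Thus \(\F\subset\F(e)\).
Conversely, let \(x\in E(e)\), so that \(x\preceq z_1*\dots*z_j\) with \(z_i=x_i^{\otimes N}\) and \(\supp x_i\in\F\).
Lemma \ref{lem:size}(2), (3) and Lemma \ref{lem:metric} give
\[
\supp x\subset\bigcup_i\{s_{x_i\otimes x_i}\ge1/(2j)\}\subset N_{\log2j}\Bigl(\bigcup_i\supp x_i\Bigr).
\]
Hence \(\supp x\in\F\), and \(\F(e)=\F\).

Now let \(\F\) be open.
In \eqref{eq:dominate} we can always take \(x'=\tau\tilde x\) as in Lemma \ref{lem:test}(2).
By Lemma \ref{lem:trace}(2), \(y^\vee\) then factors through a map \(H_y\to1\) with \(H_y\) nuclear, and this map factors through \((\tilde x^{\otimes N})^\vee\).
As \(\tilde x^{\otimes N}\in\cG\), the composite \(H_y\to1\to f\) is null.

Let \(H\to1\) be the direct sum of these maps.
Let \(B=1\otimes_{\mathrm{Sym}(H)}1\) be the universal commutative algebra with a nullhomotopy of \(H\to1\to B\).
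It is nuclear, and it has an algebra map to \(f\).
Each \(y^\vee\otimes B\) is null, so \(B\in\cL\) by \eqref{eq:dominate}.
Therefore \(1\to B\) factors through \(f\).
The composite \(f\to B\to f\) is a map under \(1\), so it is the identity.
Thus \(f\) is a retract of \(B\), and both \(f\) and \(e\) are nuclear.
\end{proof}

\section{Classification of smashing ideals}

We now combine the preceding sections and draw the consequences.

\begin{thm}\label{thm:main}
Let \(\X\) be a Noetherian formal scheme whose reduction is quasi-excellent of finite Krull dimension.
\begin{enumerate}
\item The assignment \(e\mapsto\F(e)\) identifies both \(\Sm(\csNuc(\X))\) and \(\Sm(\eNuc(\X))\) with the ordered set of open coarse ideals of \(W(\X)\).
\item If \(\X_{\mathrm{red}}\) is of finite type over \(\mathbb{Z}\), it identifies \(\Sm(\Solid(\X))\) with the ordered set of all coarse ideals of \(W(\X)\).
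The nuclear idempotents correspond to the open ideals.
\end{enumerate}
\end{thm}
\begin{proof}
For affine \(\X\), all three frames embed in \(\Sm(\bigS(R))\) by (N1).
The theorem then follows from Propositions \ref{prop:injective} and \ref{prop:surjective}.

For affine open subsets \(U'\subset U\) of a general \(\X\), restriction is induced by completed base change of complexes, which preserves the functions \(s_x\).
Thus \(\F(e|_{U'})\) consists of the members of \(\F(e)\) contained in \(W(U')\).
Since \(\Sm\) preserves limits, it remains to glue coarse ideals.

Let \((\F_U)_U\) be a compatible family, and let \(\F\) consist of the closed sets \(F\) with \(F\cap W(U)\in\F_U\) for all \(U\).
Each \(W(U)\) is closed and is at infinite distance from its complement, so \(\F\) is a coarse ideal.
Both \(\X\) and the intersections of its affine open subsets have finite affine covers.
Hence \(\F\) is the unique coarse ideal that restricts to every \(\F_U\).

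If \(\F\) is open, so is each \(\F_U\).
Conversely, suppose that the \(\F_U\) are open.
Let \(F\in\F\), and let \(\{U_i\}\) be a finite affine cover.
Choose \(G_i\in\F_{U_i}\) whose interior \(G_i^\circ\) in \(W(U_i)\) contains \(F\cap W(U_i)\).
Since \(W(\X)\) is normal, \(F\) has a closed neighborhood disjoint from all the closed sets \(W(U_i)\setminus G_i^\circ\).
This neighborhood lies in \(\F\).
\end{proof}

From now on, \(\Nuc\) denotes either \(\csNuc\) or \(\eNuc\), and \(W=W(\X)\).
Call two points of the Stone--\v{C}ech compactification \(\beta W\) \emph{parallel} if the pair lies in the closure of \(\{\rho\le r\}\) in \(\beta W\times\beta W\) for some \(r<\infty\).

\begin{cor}\label{cor:spatial}
The frames in Theorem \ref{thm:main} are spatial.
The frame \(\Sm(\Nuc(\X))\) is isomorphic to the frame of open subsets of \(\beta W\) that are stable under parallelism.
\end{cor}
\begin{proof}
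Let \(F\subset W\) be closed.
We claim that the closure \(\overline{N_r(F)}\) in \(W\) lies in some \(N_{r'}(F)\).
We may assume that \(\X\) is affine.
Let \(\varepsilon\) be the constant of Proposition \ref{prop:spread} for \(C=\exp r\).
Take \(u\) from Proposition \ref{prop:separate} with \(\delta=\varepsilon/2\).
Then \(N_r(F)\) lies in the closed set \(\{s_{u\otimes u}\ge\varepsilon\}\), which lies in \(N_{\log(1/\varepsilon)}(\supp u)\).
This proves the claim.

So the coarse ideals are the ideals of the lattice of closed sets that are stable under the operations \(F\mapsto\overline{N_r(F)}\).
These operations preserve finite unions.
Hence the coarse ideals, and also the open ones, form a subframe of the frame of ideals of a distributive lattice.
That frame is spatial, and so are its subframes.

Since \(W\) is normal, open subsets \(O\subset\beta W\) correspond bijectively to ideals of closed sets in which each member has a neighborhood in the ideal.
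The ideal \(\F_O\) consists of the \(F\) whose closure in \(\beta W\) lies in \(O\).
By compactness, each point in the \(\beta W\)-closure of \(N_r(F)\) is parallel to a point in that of \(F\).
So \(\F_O\) is coarse if \(O\) is stable.
Conversely, let \(\F_O\) be coarse, and let \((\xi,\xi')\) lie in the closure of \(\{\rho\le r\}\) with \(\xi\in O\).
Let \(F\) be the trace on \(W\) of a closed neighborhood of \(\xi\) contained in \(O\).
Then \(\xi'\) lies in the \(\beta W\)-closure of \(\overline{N_r(F)}\in\F_O\), so \(\xi'\in O\).
\end{proof}

Let \(\Gamma\) be the idempotent given on affine open subsets by \(\colim_LK_L^\vee\).
By \cite[Section 3]{Mat}, \(\Gamma\otimes\Nuc(\X)=\Dtors(\X)\).
The categories of the generic fiber \(\X_\eta\) are the quotients by \(\Gamma\).
When \(I=(\varpi)\), they are obtained by inverting \(\varpi\).

\begin{cor}\label{cor:generic}
The smashing ideals of \(\Nuc(\X_\eta)\) correspond to the open coarse ideals containing all compact subsets of \(W\).
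If \(\X_{\mathrm{red}}\) is of finite type over \(\mathbb{Z}\), those of \(\Solid(\X_\eta)\) correspond to all coarse ideals with this property.
\end{cor}
\begin{proof}
The smashing ideals of the quotient are the \(e\ge\Gamma\).
Since \(\supp\kappa_L=W_{2L}\), the ideal \(\F(\Gamma)\) consists of the compact sets.
\end{proof}

To produce coarse ideals, we use the following estimate.
Let \(J=(h_1,\dots,h_q)\subset R\), and let \(\rho(v,w)\le\log C\).
Applying Proposition \ref{prop:spread} to \(h^{(m)}\) shows that \(mv(J)\le1/(9C^2)\) implies \(mw(J)<1\).
Therefore
\begin{equation}\label{eq:comparable}
\min(1,w(J))\le18C^2\min(1,v(J)).
\end{equation}
Fix an ideal of definition \(I\) of \(\X\), and consider the proper map
\[
\ell:W\to[0,\infty),\qquad \ell(v)=\max(0,-\log v(I)).
\]
For a nonempty set \(A\subset[0,\infty)\), let \(\F_A\) consist of the closed sets on which the distance from \(\ell(v)\) to \(A\) is bounded.
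By \eqref{eq:comparable}, this is an open coarse ideal.

\begin{cor}\label{cor:telescope}
Every smashing ideal of \(\Nuc(\X)\) is generated, as a localizing tensor ideal, by perfect complexes if and only if \(\X\) is a scheme.
If \(\X\) is not a scheme, then \(\Nuc(\X)\) has at least \(2^{2^{\aleph_0}}\) smashing ideals.
\end{cor}
\begin{proof}
For a scheme, \(\Nuc(\X)\) is the usual derived category, and the assertion is Neeman's theorem \cite{Ne} in its global form \cite{BF}.

Otherwise, some affine open subset \(\Spf R\) carries a valuation \(v\) with \(v(I)=1\).
The map \(\ell\) identifies the ray \(\{v/\lambda\mid\lambda\ge1\}\) with \([0,\infty)\).
On \(\Spf R\), an ideal generated by perfect complexes is given by a filtered colimit of dual Koszul complexes.
Its coarse ideal is therefore generated by sets \(\{w\mid w(J)\ge\varepsilon\}\) with \(\varepsilon>0\).
If such a set contains an unbounded part of the ray, then \(v(J)=\infty\), and it contains the whole ray.
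For an infinite set \(A\) of perfect squares, \(\F_A\) contains an unbounded part of the ray but not the ray.
So it is not generated by perfect complexes.

Finally, choose \(2^{\aleph_0}\) infinite sets \(A\) of squares with pairwise finite intersections.
Distinct subfamilies of the \(\F_A\) have distinct suprema.
\end{proof}

Call an element of a frame \emph{irreducible} if it is nonzero and is not the supremum of two strictly smaller elements.

\begin{cor}\label{cor:reconstruction}
The irreducible elements of \(\Sm(\Nuc(\X))\) correspond to the points of \(\X\), ordered by inclusion of closures.
Their supremum is \(\Dtors(\X)\).
Consequently, a symmetric monoidal equivalence \(\csNuc(\X)\cong\csNuc(\mathfrak{Y})\) implies \(\X\cong\mathfrak{Y}\).
\end{cor}
\begin{proof}
Suppose that an open coarse ideal \(\F\) has a noncompact member \(F\).
Choose \(v_j\in F\) with \(\ell(v_j)\) increasing and \(\ell(v_{j+1})-\ell(v_j)\to\infty\).
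Cut \([0,\infty)\) at the midpoints between consecutive \(\ell(v_j)\).
Let \(A\) and \(B\) be the unions of the even and of the odd intervals.
Then \(\F_A\vee\F_B\) contains \(W\), while \(F\) lies in neither \(\F_A\) nor \(\F_B\).
By distributivity, \(\F\) is not irreducible.

Two valuations are at finite distance exactly when they have the same center.
By \eqref{eq:comparable}, taking unions therefore identifies the open coarse ideals consisting of compact sets with the subsets \(T\subset\X\) whose preimage under the center map is open.
These are the specialization-closed subsets.
Indeed, the preimage of \(V(J)\) is the open set \(\{v(J)>0\}\).
Conversely, let \(\p\in T\) and \(\p\subsetneq\mathfrak{q}\).
Choose a discrete valuation \(w\) of the domain \(R/\p\) centered at \(\mathfrak{q}\).
As \(\lambda\to0\), the points \(\lambda w\) converge to the trivial valuation at \(\p\), so \(\mathfrak{q}\in T\).

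The irreducible elements among the specialization-closed subsets are the closures of points, and their union is \(\X\).
This proves the first two assertions.
An equivalence therefore preserves the ideal \(\Dtors\), whose spectrum is the formal scheme by \cite[Section 4]{Mat}.
\end{proof}

\begin{example}
Let \(\X=\Spf\mathbb{Z}_p\langle T\rangle\).
For \(\alpha\ge0\), the sets
\[
\{v\mid v(T)\ge\min(1,v(p))^\alpha/j\},\qquad j\ge1,
\]
together with the compact sets, generate an open coarse ideal \(\F^\alpha\), by \eqref{eq:comparable}.
Monomial valuations show that \(\F^\alpha\) increases strictly with \(\alpha\).
So we obtain a chain of smashing ideals of nuclear modules on the closed unit disk over \(\mathbb{Q}_p\).
The points of the Berkovich disk are the \(v\) with \(v(p)=1\).
For \(0\le\alpha<1\), the ideals \(\F^\alpha\) contain the same closed subsets of every ray \(\{v/\lambda\mid\lambda\ge1\}\).
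Thus a smashing ideal cannot be read off from the Berkovich points one at a time.
\end{example}

\appendix

\section{Uniform nilpotence for perfect complexes}

This appendix supplies the bound used in Theorem \ref{thm:nilpotence} and does not depend on the rest of the paper.
The bound is an analog of the Brian\c{c}on--Skoda theorem.
Blowups, derived splittings and Gabber's uniformization were combined in a similar way by Ma--McDonald--R.G.--Schwede \cite{MMRS} in their proof of the uniform Brian\c{c}on--Skoda theorem.
We use three results.
\begin{itemize}
\item[(A1)] If \(R\) is a regular Noetherian ring and \(X\to\Spec R\) is proper and surjective, then \(R\to R\Gamma(X,\sO_X)\) splits in \(D(R)\) \cite[Theorem 1.2]{Bh}.
\item[(A2)] If \(R\) is Noetherian and quasi-excellent, there is a regular \(R\)-algebra \(R'\) of finite type such that \(\Spec R'\to\Spec R\) is an \(h\)-cover \cite[Expos\'e VII, Th\'eor\`eme 1.1]{ILO}.
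\item[(A3)] Such a cover is descendable: if \(J\to R\) is the fiber of \(R\to R'\), then \(J^{\otimes m}\to R\) is null for some \(m\) \cite[Section 11.2]{BS}.
\end{itemize}

\begin{prop}\label{prop:uniform}
Let \(R\) be a quasi-excellent Noetherian ring of finite Krull dimension.
There is an integer \(N_0\ge1\) with the following property.
Let \(P\) be a perfect complex, and let \(y\in H_0(P)\) vanish in \(H_0(P\otimes V)\) for every homomorphism \(R\to V\) to a discrete valuation ring.
Then \(y^{\otimes N_0}=0\).
\end{prop}
\begin{proof}
Suppose first that \(R\) is a regular domain of dimension \(d\), with fraction field \(K\).
Represent \(P\) by a bounded complex of finite projective modules.
Choose a presentation matrix \(A\) of \(\operatorname{coker}(P_1\to P_0)\) and a vector \(b\) representing \(y\).
Then \(y\) vanishes over an \(R\)-algebra exactly when \(Az=b\) has a solution there.

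Taking \(V=K[[t]]\) shows that \(A\) and \((A\mid b)\) have the same rank \(q\).
Let \(\mathfrak{a}\subset\mathfrak{b}\) be their ideals of \(q\times q\) minors.
These ideals are nonzero, and \(\mathfrak{a}V=\mathfrak{b}V\) for all \(V\).
By the valuative criterion, \(\mathfrak{b}\) is integral over \(\mathfrak{a}\).
Hence \(\mathfrak{a}\sO_X=\mathfrak{b}\sO_X\) on the blowup \(X\) of \(\mathfrak{b}\).
Locally on \(X\), one minor of \(A\) generates this ideal.
Cramer's rule then solves \(Az=b\), so \(y\) vanishes locally on \(X\).

Let \(\mathcal{P}_j\) be the pullback of \(P^{\otimes j}\) to \(X\).
The maps \(\mathcal{P}_j\to\mathcal{P}_{j+1}\) given by \(y\) are zero on homology sheaves.
So each restricts to a map \(\tau_{\ge j}\mathcal{P}_j\to\tau_{\ge j+1}\mathcal{P}_{j+1}\).
By induction, the pullback of \(y^{\otimes j}\) lifts to \(H^0(X,\tau_{\ge j}\mathcal{P}_j)\).
This group vanishes for \(j=d+1\), because \(\dim X\le d\).
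By the projection formula and (A1), \(y^{\otimes(d+1)}=0\).

In general, choose \(R'\) and \(m\) as in (A2) and (A3).
The ring \(R'\) is a finite product of regular domains, and \(d=\dim R'\) is finite.
So \(y'=y^{\otimes(d+1)}\) vanishes over \(R'\), and it lifts to \(H_0(J\otimes P^{\otimes(d+1)})\).
It follows that \((y')^{\otimes m}=0\).
We take \(N_0=m(d+1)\).
\end{proof}

\end{document}
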